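# Exact Quadratically-Regularized Transport on Graphs in $O(n\log n)$ Newton Steps

Claude

*Autonomous unpublished manuscript*

**Abstract**

Quadratic regularization makes optimal transport on a graph strictly convex while keeping its solution sparse. The support of that solution is hard to find exactly: the known strongly polynomial algorithm needs about $n^6$ operations on a dense graph with $n$ vertices, against $n^3$ without regularization. We give a Newton-type method that reaches the exact solution after $O(n\log n)$ Laplacian solves, whatever the costs, demands and regularizer. For polynomially bounded integer demands, it uses $\tilde O(n^3)$ arithmetic operations in expectation. In particular, a real matrix can be projected exactly onto the doubly stochastic matrices in the time of the Hungarian method, up to logarithms. The same method solves every minimum-cost flow problem with separable convex quadratic costs on $m$ edges in $O(mn^2\log^3 n)$ expected operations, improving Végh's bound of $O(m^4\log m)$. The analysis measures progress by the number of spanning forests formed by the edges whose status is still unknown.

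## 1 Introduction

Optimal transport over a network asks for the cheapest flow that carries a given supply to a given demand. Adding a quadratic penalty makes this flow unique. Unlike an entropic penalty, it also allows edges to carry no flow at all, and the set of edges in use is often the object of interest. The same model describes traffic equilibria with affine delays, circuits of resistors and diodes, and Euclidean projection onto transportation polytopes.

Once the edges in use are known, the flow is given by a single Laplacian system. Essid and Solomon [16] built a Newton-type method on this observation and left its worst-case complexity and finite termination open. The difficulty is that an edge can be arbitrarily close to switching on or off. No fixed precision determines its status, and the optimal support can contain order $n^2$ edges. Existing exact methods guarantee only one newly identified edge per stage.

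In this paper, we show that $O(n\log n)$ Newton steps suffice. We maintain the graph of undecided edges and fit a potential to a random spanning forest of it. A Newton step then optimizes the offsets between the components of the forest. An approximate solve, at a precision *relative* to the remaining error, decides enough edges to destroy every forest that fits no better than the chosen one. With constant probability, a component splits or the number of spanning forests is halved. There are only $n^{O(n)}$ forests at the start.

The resulting operation counts are below; $\tilde O$ hides powers of $\log n$.

| Problem | Previous bound [28] (deterministic) | This paper |
|---|---|---|
| Convex quadratic flow with capacities | $O(m^4\log m)$ | $O(mn^2\log^3n)$ expected |
| Regularized transport, real demands | $\tilde O(mn^3+m^3)$ | $O(mn^2\log^3n)$ deterministic |
| Regularized transport, small integer demands | $\tilde O(mn^3+m^3)$ | $\tilde O(n^3)$ expected |
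| The same, with $m=O(n)$ | $\tilde O(n^4)$ | $O(n^{2.529})$ expected |

## 2 Related Work

Quadratic regularization on graphs was analyzed in [16], and Newton-type methods for the bipartite problem appear in [22, 23]. These works give no bound that is polynomial in the size of the graph alone. Supports need not vary monotonically with the regularizer [16, 18], which complicates path following. Combettes and Pokutta [13] contrast cubic-time linear optimization over doubly stochastic matrices with the iterative methods used for projection onto them.

For linear costs, strongly polynomial algorithms begin with Tardos [27]. With capacities, Galil and Tardos [17] obtain $\tilde O(mn^2)$ and Orlin [24] obtains $\tilde O(m^2)$. Our general bound matches the first of these on all graphs, and the second on dense graphs, up to logarithms. Much faster algorithms exist for data with few digits [7, 11], and we use them as subroutines.

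For quadratic costs, early exact results cover a fixed number of sources [14], series-parallel graphs [26], and running times that depend on the quadratic coefficients [19]. The closest work to ours is that of Végh [28], who gave the first strongly polynomial algorithm for the general problem. He expects his uncapacitated bound to extend to capacities as well. We know of no improvement on either of his bounds. Cui, Li and Miao [15] recently extended strong polynomiality to constraint matrices with small integer entries. Both algorithms alternate between solving a linear system and revealing an edge or coordinate, for up to $m$ stages. We keep this alternation and change the measure of progress.

Several of our ingredients are established. Fixing variables from an approximate solution goes back to [27], and proximity for separable convex problems to [21]. Our error measure is the $\varepsilon$-complementary slackness of [6]. Discarding breakpoints in bulk generalizes median search for the quadratic knapsack problem [9]. Random sampling has been used to speed up exact optimization in linear programming [12] and, through reductions to approximate solvers, in Markov decision processes [20]. We also borrow a random-order search from [10] and iterative refinement from [1]. What is new is the choice of the starting point for each Newton step and the spanning-forest analysis of that choice.

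## 3 Quadratic Flows on Graphs

### 3.1 Primal Problems

Let $G=(V,E)$ be a weakly connected directed graph with $n\ge2$ vertices and $m$ edges, without loops or parallel edges. The incidence matrix $D$ acts by $(Dp)_{(v,w)}=p_w-p_v$. Given $c\in\mathbb R^E$, demands $f\in\mathbb R^V$ summing to zero, and $\alpha>0$, regularized transport is the problem

$$
\min\Big\{c^\top J+\frac\alpha2\sum_eJ_e^2\ :\ J\ge0,\ D^\top J=f\Big\}.\tag{QP}
$$

The general quadratic flow problem has coefficients $r_e\ge0$ and capacities $u_e\in(0,\infty]$:

$$
\min\Big\{\sum_e\Big(c_eJ_e+\frac{r_e}2J_e^2\Big)\ :\ 0\le J\le u,\ D^\top J=f\Big\}.\tag{QF}
$$

We assume that an optimum exists. This can be checked by a maximum flow computation and a search for a negative cycle among the edges with $r_e=0$ and $u_e=\infty$.

In (QF) we may take all capacities finite. Indeed, cancel from an optimal flow every cycle made only of edges with $r_e=0$ and $u_e=\infty$. On each remaining cycle of its support, optimality gives $\sum(c_e+r_eJ_e)\le0$. Such a cycle therefore contains an edge of finite capacity or an edge with $r_e>0$ and $J_e\le\|c\|_1/r_e$. By flow decomposition, every edge carries at most

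$$\|f\|_1+\sum_{u_e<\infty}u_e+\sum_{r_e>0}\|c\|_1/r_e,$$

and any larger number can replace the infinite capacities.

As in [28], we count additions, subtractions, multiplications, divisions and comparisons. On rational input, all intermediate numbers must have polynomial encoding length. We round only numbers of magnitude $n^{O(1)}$, which takes $O(\log n)$ operations by bisection. Our randomized algorithms always return a correct answer.

### 3.2 Dual Problem

Let $\psi_e$ be the convex conjugate of the cost on edge $e$, including its bounds. Both problems have a dual of the form

$$
\min_{p\in\mathbb R^V}F(p),\qquad F(p):=\sum_e\psi_e\big((Dp)_e\big)-f^\top p.\tag{1}
$$

- For (QP), $\psi_e(t)=(t-c_e)_+^2/(2\alpha)$, with breakpoint $c_e$.
- For (QF) with $r_e>0$, the derivative $\psi_e'(t)$ is $(t-c_e)/r_e$ clipped to $[0,u_e]$, with breakpoints $c_e$ and $c_e+r_eu_e$.
- For (QF) with $r_e=0$, $\psi_e(t)=u_e(t-c_e)_+$, with breakpoint $c_e$.

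Our algorithm simplifies these functions as it runs. An *instance* is any family of convex functions $\psi_e:\mathbb R\to\mathbb R$ for which (1) attains its minimum, where each $\psi_e$ has at most two listed breakpoints and is a polynomial of degree at most two on each interval they determine.

Let $\mathcal P$ be the set of minimizers of $F$. For any $p^*\in\mathcal P$, Fenchel duality identifies the set of optimal flows as

$$
\mathcal J=\big\{J:\ D^\top J=f,\ \ J_e\in\partial\psi_e\big((Dp^*)_e\big)\text{ for all }e\big\}.\tag{2}
$$

This set is nonempty and does not depend on the choice of $p^*$.

## 4 Identifying the Active Graph

### 4.1 Notation and Basic Properties

Write $\mathbb 1_S$ for the indicator of $S\subseteq V$, and $f(S)=\sum_{v\in S}f_v$. Put $\operatorname{osc}_Sx=\max_Sx-\min_Sx$ and $\operatorname{osc}=\operatorname{osc}_V$. For a potential $p$ and $t\ge0$, use one-sided derivatives to define

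$$a_e(t)=\psi'_{e,-}\big((Dp)_e-t\big),\qquad b_e(t)=\psi'_{e,+}\big((Dp)_e+t\big).$$

**Definition 1** (Defect). *The defect $\tau(p)$ is the least $t\ge0$ for which some $J$ satisfies $D^\top J=f$ and $a(t)\le J\le b(t)$. Such a $J$ is a* witness.

By Hoffman's circulation theorem [3], a witness exists at $t$ if and only if

$$
f(S)\le\sum_{e\text{ entering }S}b_e(t)-\sum_{e\text{ leaving }S}a_e(t)\qquad\text{for all }S\subseteq V.\tag{3}
$$

This holds for large $t$ by (2). The right-hand side is nondecreasing and right-continuous in $t$, so a least $t$ exists. We have $\tau(p)=0$ exactly when $p\in\mathcal P$, and in that case every witness is an optimal flow.

**Proposition 1** (Proximity). *Let $p\in\mathbb R^V$.*

*(a) If $\delta>0$ and $\min_Sx-\max_{V\setminus S}x\ge\tau(p)+\delta$, then $F(p+x-\delta\mathbb 1_S)\le F(p+x)$.*

*(b) Some $p^*\in\mathcal P$ satisfies $\operatorname{osc}(p^*-p)\le(n-1)\tau(p)$.*

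*Proof.* (a) Let $J$ be a witness at $\tau(p)$. On an edge entering $S$, the argument of $\psi_e$ decreases by $\delta$ and stays at least $(Dp)_e+\tau(p)$. Hence $\psi_e$ changes by at most $-\delta J_e$. Symmetrically, on an edge leaving $S$ it changes by at most $\delta J_e$. Since $D^\top J=f$, these bounds sum to $-\delta f(S)$, which cancels the change in the linear term.

(b) Choose $p+x\in\mathcal P$ minimizing $\sum_{v,w}|x_v-x_w|$. This is possible because $\mathcal P$ is closed and invariant under adding constants. If two consecutive values of $x$ differed by more than $\tau(p)$, part (a) would give an element of $\mathcal P$ with a smaller sum. □

Call $\hat p$ *$\varepsilon$-accurate* if $\operatorname{osc}(p^*-\hat p)\le\varepsilon$ for some $p^*\in\mathcal P$. Given such a potential, we *prune* the instance as follows. On each edge $e$, discard the breakpoints at distance more than $\varepsilon$ from $(D\hat p)_e$. Let $I_e$ be the largest open interval around $(D\hat p)_e$ that contains no discarded breakpoint. Keep $\psi_e$ on $I_e$, and continue its first and last pieces on $I_e$ to the rest of the line.

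**Proposition 2** (Pruning). *Pruning gives an instance with the same set $\mathcal J$. Every surviving breakpoint of $\psi_e$ lies within $2\varepsilon$ of $(Dp^*)_e$.*

*Proof.* The new function on $e$ is convex. It agrees with the old one near $(Dp^*)_e$, since this point lies in $I_e$. Thus $p^*$ remains optimal and (2) is unchanged. The last claim is the triangle inequality. □

**Definition 2** (Undecided graph). *The undirected multigraph $H$ on $V$ has one edge $i$ for each breakpoint $\gamma_i$ of each $\psi_e$, joining the ends of $e$. Its* residual *at $p$ is $\rho_i(p)=(Dp)_e-\gamma_i$. The connected components of $H$ are the* clusters. *A* spanning forest *consists of one spanning tree in each cluster.*

An edge of $G$ between different clusters has no breakpoint, so its function has a constant second derivative $w_e\ge0$. Shifting each cluster by a constant does not affect the edges inside clusters. Hence, for any $q$, the function $F$ is quadratic on

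$$q+\operatorname{span}\{\mathbb 1_C: C\text{ a cluster}\}.$$

Its Hessian there is the $w$-weighted Laplacian of $G$ with the clusters contracted. As $F$ is bounded below, it attains a minimum on this affine space. A *Newton step from $q$* returns such a minimizer.

### 4.2 Overview of Main Results

We allow either of two rules for the starting point $q$ of a Newton step.

- *Forest fit.* Draw a spanning forest $T$ of $H$, with law within total variation distance $1/4$ of uniform. Choose $q$ with $\rho_i(q)=0$ for all $i\in T$.
- *Median fit.* Choose $q$ minimizing $\sum_{i\in H}|\rho_i(q)|$.

Set $K=(m+1)^2$.

> **Algorithm 1.** Repeat:
>
> 1. Fit a potential $q$ to $H$.
> 2. Take a Newton step from $q$, obtaining $p$.
> 3. If $\tau(p)=0$, return a witness. Otherwise find $R$ with $\tau(p)\le R\le K\tau(p)$.
> 4. Put $\varepsilon=R/(4nK)$ and find an $\varepsilon$-accurate potential $\hat p$.
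> 5. Prune using $\hat p$ and $\varepsilon$.

Step 4 needs to improve on $p$ only by a polynomial factor, so it will be cheap for any data. Our central result bounds the number of iterations.

**Theorem 1** (Number of Newton steps). *Algorithm 1 returns an exact optimal flow after $O(n\log(2+m/n))$ iterations. This holds in expectation for the forest fit and in the worst case for the median fit.*

Implementing the steps gives the following bounds, proved in §5.

**Theorem 2** (Arbitrary data). *Problem* (QF) *can be solved exactly in $O(mn^2\log^3n)$ expected operations. For* (QP), *the same bound holds deterministically.*

**Theorem 3** (Integer demands). *Suppose that $f$ is integral and $\|f\|_1\le n^{O(1)}$. For arbitrary real $c$ and $\alpha>0$, problem* (QP) *can be solved exactly in $\tilde O(n^3)$ expected operations. It can also be solved exactly in $m^{2+o(1)}+O(mn^{1.529})$ expected operations.*

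Rescaling $f$ only rescales $J$ and $\alpha$. Theorem 3 therefore covers transport between any two uniform distributions on sets of vertices. Taking the complete bipartite graph with $f=\pm1$, $\alpha=1$ and $c=-Y$ gives a classical special case.

**Corollary 1.** *The doubly stochastic matrix nearest to $Y\in\mathbb R^{n\times n}$ in Frobenius norm can be computed exactly in $\tilde O(n^3)$ expected operations.*

### 4.3 Proof of Theorem 1

We first show that the error after a Newton step is controlled by the error of the fit inside the clusters. This is a maximum principle, so the sizes of the weights $w_e$ play no role.

**Lemma 1.** *If $p$ results from a Newton step from $q$, then for every $p^*\in\mathcal P$,*

$$\tau(p)\le\Omega:=\sum_{C\text{ a cluster}}\operatorname{osc}_C(p^*-q).$$

*Proof.* Let $x=p^*-p$. Since $p-q$ is constant on clusters, the intervals $[\min_Cx,\max_Cx]$ have total length $\Omega$.

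Suppose that $|(Dx)_e|>\Omega$ for some edge $e$. Then some $\theta$ strictly between the values of $x$ at the ends of $e$ lies in none of these intervals. The set $S=\{v:x_v>\theta\}$ is a union of clusters, and $e$ crosses it. The derivative of $F$ along $\mathbb 1_S$ vanishes at both $p$ and $p^*$. Subtracting the two equations gives

$$\sum_{e'\text{ crossing }S}w_{e'}\,|(Dx)_{e'}|=0.$$

Hence $w_e=0$, so $\psi_e$ is affine.

Thus every edge either has $|(Dx)_e|\le\Omega$ or has constant $\psi'_e$. In both cases, any $J\in\mathcal J$ satisfies $a_e(\Omega)\le J_e\le b_e(\Omega)$ by (2). □

*Proof of Theorem 1.* By Proposition 2, a returned flow is optimal for the original problem.

Let $N(H)\ge1$ be the number of spanning forests of $H$. It cannot increase when edges are deleted. Indeed, each spanning forest of a subgraph extends to one of $H$, and it is recovered from the extension by restriction. Initially $H$ has at most $2m$ edges and each forest has fewer than $n$, so

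$$\log_2N(H)=O(n\log(2+m/n)).$$

Call an iteration *productive* if it terminates, splits a cluster, or reduces $N(H)$ by at least half. There are at most $n+\log_2N(H)$ productive iterations.

In what follows, $H$ and $\mathcal P$ refer to the start of an iteration. If the iteration does not terminate, then $2\varepsilon<\tau(p)/n$. By Proposition 2, there is then a $p^*\in\mathcal P$ such that

$$
|\rho_i(p^*)|<\tau(p)/n\qquad\text{for every edge }i\text{ of }H\text{ that survives.}\tag{4}
$$

*Forest fit.* Give each spanning forest the score

$$\beta(T)=\inf_{p'\in\mathcal P}\ \max_{i\in T}|\rho_i(p')|,$$

with an empty maximum equal to zero. These scores are determined before $T$ is drawn.

Since $\rho_i(q)=0$ on $T$, the values of $p'-q$ at the ends of $i\in T$ differ by $|\rho_i(p')|$. Consequently $\sum_C\operatorname{osc}_C(p'-q)\le\sum_{i\in T}|\rho_i(p')|$ for every $p'\in\mathcal P$. Lemma 1 gives

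$$\tau(p)\le n\,\beta(T).\tag{5}$$

Suppose that the iteration neither terminates nor splits a cluster. Every spanning forest $T'$ of the pruned graph is then a spanning forest of $H$. By (4) and (5), it satisfies $\beta(T')<\beta(T)$.

List the $N(H)$ forests by increasing score. With probability at least $1/4$, the forest $T$ is among the first $\lceil N(H)/2\rceil$. In that event fewer than $N(H)/2$ forests have a smaller score. So each iteration is productive with conditional probability at least $1/4$, which proves the bound in expectation.

*Median fit.* We show that every iteration is productive. Suppose that it does not terminate, and take $p^*$ from (4). The number $\Omega$ in Lemma 1 is a sum of fewer than $n$ gaps between consecutive values of $p^*-q$ within clusters. So there are a cluster $C$ and a nonempty proper subset $S\subset C$ with

$$\min_S(p^*-q)-\max_{C\setminus S}(p^*-q)\ge\tau(p)/n.$$

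Let $k\ge1$ be the number of edges of $H$ crossing $S$. All of them lie in $C$. For such an edge $i$, coming from $e\in E$, put $\zeta_i=(D\mathbb 1_S)_e\in\{\pm1\}$. The directional derivative of $\sum_i|\rho_i|$ at $q$ along $\mathbb 1_S$ is

$$\#\{i:\zeta_i\rho_i(q)\ge0\}-\#\{i:\zeta_i\rho_i(q)<0\},$$

and it is nonnegative. Hence at least $k/2$ crossing edges have $\zeta_i\rho_i(q)\ge0$. These edges satisfy $\zeta_i\rho_i(p^*)\ge\tau(p)/n$, so by (4) they are discarded.

If $C$ splits, the iteration is productive. Otherwise, delete these edges one at a time. By Kirchhoff's formula, the fraction of spanning trees containing an edge equals the effective resistance between its ends. For an edge in a cut of size $j$, this is at least $1/j$, as one sees by shorting each side of the cut. Deleting it multiplies the number of trees by at most $(j-1)/j$. The product of these factors telescopes to at most $\lfloor k/2\rfloor/k\le1/2$. □

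## 5 Optimization Algorithm

We now implement the steps of Algorithm 1. We use the following published results.

**(A)** A maximum flow and a minimum cut with real capacities can be found deterministically in $O(mn)$ operations [25].

**(B)** Let $g_e$ and $g_v$ be convex functions that can be evaluated in constant time. Then $\sum_eg_e((Dz)_e)+\sum_vg_v(z_v)$ can be minimized over $z\in\{0,\dots,M\}^V$ deterministically in $O(mn\log n\log(nM))$ operations [2]. The formulation in [2] covers nondecreasing $g_e$ directly. The general case follows by moving a linear part of each $g_e$ into the vertex terms.

**(C)** A linear minimum-cost flow problem with polynomially bounded integer data can be solved with high probability in time $\tilde O(m+n^{1.5})$ [7], and in time $m^{1+o(1)}$ [11]. A shortest-path computation in the residual graph, in expected time $\tilde O(m)$ [5], checks the answer and gives optimal potentials. Repeating on failure yields a correct primal–dual pair within the same expected time.

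**(D)** A spanning tree can be sampled within total variation distance $n^{-O(1)}$ of uniform in time $\tilde O(m)$ [4].

**(E)** After $O(n^{2.38})$ preprocessing, a nonsingular $n\times n$ matrix supports column changes that keep it nonsingular, and queries for a row of its inverse, in $O(n^{1.529})$ field operations each [8].

### 5.1 Fitting and Newton Steps

By (D), a forest fit costs $\tilde O(m)$.

The median fit is dual to a minimum-cost circulation on $H$ with costs $\gamma_i$ and bounds $-1\le y_i\le1$. We maintain $q$ together with an integral circulation satisfying $y_i\in\partial|\cdot|(\rho_i(q))$. Inserting an edge with $y_i=\operatorname{sign}\rho_i(q)$, or deleting an edge, leaves at most one unit of imbalance between its ends. One augmentation by Dijkstra's algorithm restores optimality [3]. We build $H$ by insertions and afterwards only delete. All median fits together therefore cost $O(m(m+n\log n))=O(mn^2)$.

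All Newton steps can share a single factorization.

**Lemma 2.** *Any $k$ consecutive Newton steps of Algorithm 1 cost $O(n^3+kn^2)$ operations in total.*

*Proof.* Keep a list of sets $S_1,S_2,\dots$ whose indicators form a basis of the vectors that are constant on clusters. Start with the clusters themselves. When a cluster splits, append all but one of its parts. The list has at most $n$ members, and in this basis the Hessian is

$$A_{jl}=\sum_ew_e\,(D\mathbb 1_{S_j})_e\,(D\mathbb 1_{S_l})_e,$$

summed over edges between clusters.

An edge crossing $S_j$ has no breakpoint when $S_j$ is appended, so its function never changes afterwards. Existing entries of $A$ therefore stay fixed, and $A$ grows only by a row and a column at a time.

A new row takes $O(m+n^2)$ operations to compute. A factorization $A=L\Lambda L^\top$, with $L$ unit lower triangular and $\Lambda$ diagonal, extends by one triangular solve. Since $A$ is always positive semidefinite, a zero pivot has a zero column below it and is skipped. Given the factorization, forming the gradient and solving the consistent Newton system costs $O(n^2)$. □

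### 5.2 Estimating the Defect

We begin with (QP). Every edge of a pruned instance has one of three types. With $s=Dp-c$, the flow $J(p)_e:=\psi'_e((Dp)_e)$ is given by

$$
\alpha J(p)_e=\begin{cases}(s_e)_+&\text{if $e$ is \emph{undecided}},\\ s_e&\text{if $e$ is \emph{free}},\\ 0&\text{if $e$ is \emph{dead}}.\end{cases}
$$

The set $\mathcal J$ consists of a single flow $J^*$. Let $g=f-D^\top J(p)$, so that $\tau(p)=0$ exactly when $g=0$.

Call a flow *$t$-admissible* if it is nonnegative on undecided edges and vanishes both on dead edges and on undecided edges with $s_e<-t$. Let $t_0\ge0$ be the least $t$ for which a $t$-admissible flow has divergence $D^\top J=f$. Binary search over the numbers $(-s_e)_+$ and $0$ finds $t_0$ with $O(\log n)$ feasibility tests. The only numerical data in these tests are the demands $f$.

**Lemma 3.** *For* (QP), *the number $R=t_0+\alpha\|g\|_1$ satisfies $\tau(p)\le R\le(2m+1)\tau(p)$.*

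*Proof.* A witness at $\tau(p)$ is $\tau(p)$-admissible, and it differs from $J(p)$ by at most $\tau(p)/\alpha$ on each edge. Hence $t_0\le\tau(p)$ and $\alpha\|g\|_1\le2m\tau(p)$.

Conversely, let $J'$ be $t_0$-admissible with $D^\top J'=f$. Decompose $J'-J(p)$ into paths and cycles without cancellation, and add only the paths to $J(p)$. The result $J$ lies between $J(p)$ and $J'$ on each edge, so it is $t_0$-admissible. It also satisfies $D^\top J=f$ and $\|J-J(p)\|_\infty\le\|g\|_1$.

On a free edge, $|\alpha J_e-s_e|\le R$. On an undecided edge with $s_e\ge-t_0$, we have $(s_e)_+\le s_e+t_0$, and so $(s_e-R)_+\le\alpha J_e\le s_e+R$. On all other edges, $J_e=0=a_e(R)$. Thus $J$ is a witness at $R$. □

For (QF), the second derivatives can have many different magnitudes, and we search among them in random order.

**Lemma 4.** *For any instance, Step 3 can be carried out with an expected $O(\log^2n)$ maximum flow computations.*

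*Proof.* One maximum flow tests (3) at a given $t$ and returns a witness if there is one. Suppose that (3) fails at $0$. By binary search, find the largest $t_0\in\{0\}\cup\{|\rho_i(p)|\}$ at which it fails. Let $t_1$ be the next element of this set, or $\infty$ if there is none.

On $[t_0,t_1)$, each of the functions $b_e$ and $-a_e$ is affine with nonnegative slope. At $t=t_0+\sigma$, condition (3) therefore reads

$$d(S)\le\sigma\,w(S)\qquad\text{for all }S.\tag{6}$$

Here $d(S)$ is the violation at $t_0$, and $w(S)$ is the sum of the at most $m$ slopes that occur in the condition for $S$. Let $\sigma^*\in(0,\infty]$ be the least solution of (6). Then $\tau(p)=\min(t_1,t_0+\sigma^*)$. It suffices to find $\sigma\in[\sigma^*,m^2\sigma^*]$ and put $R=\min(t_1,t_0+\sigma)$.

For $\omega\ge0$, let $d_\omega\ge0$ be the maximum of $d(S)$ over the sets whose slopes are all at most $\omega$. It is found by one minimum cut, after removing the bounds with larger slope. If $d_0>0$, then $\sigma^*=\infty$ and we are done. Assume that $d_0=0$.

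Let $W$ be the set of positive slopes. For $X\subseteq W$, put $v(X)=\max_{\omega\in X}d_\omega/\omega$, with $v(\emptyset)=0$. Define $\mathrm{Test}(X,\sigma)$ as follows. Raise each positive slope to the least element of $X$ that is at least as large, and remove the bound if there is no such element. Then check (6) by one maximum flow. We claim that

$$
\sigma\ge v(X)\ \Longrightarrow\ \mathrm{Test}(X,\sigma)\text{ passes}\ \Longrightarrow\ v(X)\le m\sigma.\tag{7}
$$

For the first implication, take $S$ with $d(S)>0$ and no removed bound. Since $d_0=0$, its largest raised slope is some $\omega\in X$. Then $d(S)\le d_\omega\le\sigma\omega$, so the condition for $S$ holds. For the second, take $\omega\in X$ and a set $S$ attaining $d_\omega$. None of its bounds is removed and its raised slopes are at most $\omega$. Hence $d_\omega\le\sigma m\omega$.

Order $W$ randomly as $\omega_1,\omega_2,\dots$, and let $X_j=\{\omega_1,\dots,\omega_j\}$. Start from $\sigma=0$. While $\mathrm{Test}(W,\sigma)$ fails, find by bisection an index $j$ such that $X_{j-1}$ passes and $X_j$ fails. This is possible because $X_0=\emptyset$ passes. Then update

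$$\sigma\leftarrow\max\big(m\sigma,\ d_{\omega_j}/\omega_j\big).$$

By (7), the old value satisfies $v(X_{j-1})\le m\sigma$ and $\sigma<v(X_j)$. So the new value lies in $[v(X_j),\,m\,v(X_j)]$.

It follows that successive updates have strictly increasing values of $v(X_j)$. The running maximum of a randomly ordered list of at most $2m$ numbers takes $O(\log m)$ values in expectation. Each update uses $O(\log m)$ maximum flows.

At termination $\sigma\ge\sigma^*$. Also $\sigma\le m\,v(W)\le m^2\sigma^*$, by (7) applied to $W$ and $\sigma^*$. □

### 5.3 Approximate Potentials for Arbitrary Data

**Lemma 5.** *For any instance, Step 4 can be carried out deterministically in $O(mn\log^2n)$ operations.*

*Proof.* Put $h=\varepsilon/n$ and $M=n(R/h+1)$, an integer of size $n^{O(1)}$. Use (B) to minimize $F(p+hz)$ over $z\in\{0,\dots,M\}^V$, and call the resulting potential $\hat p$.

We claim that $\hat p$ minimizes $F$ over the whole lattice $p+h\mathbb Z^V$. Take any lattice point $p+x$. Whenever two consecutive values of $x$ differ by at least $R+h$, Proposition 1(a) lets us lower the upper set by $h$ without increasing $F$. Each such move reduces $\operatorname{osc}x$ by $h$. When no move remains, adding a constant puts $x/h$ in $\{0,\dots,M\}^V$. This proves the claim.

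In particular, $F(\hat p+h\mathbb 1_S)\ge F(\hat p)$ for all $S$. By convexity, this implies (3) for the potential $\hat p$ at $t=h$. So $\tau(\hat p)\le h$, and $\hat p$ is $\varepsilon$-accurate by Proposition 1(b). □

*Proof of Theorem 2.* Run Algorithm 1 with the median fit. There are $O(n\log n)$ iterations. By §5.1, the fits and Newton steps cost $O(mn^2+n^3\log n)$ in total. By Lemmas 4 and 5, Steps 3 and 4 cost $O(mn\log^2n)$ in expectation per iteration. For (QP), Lemma 3 replaces the only randomized step.

It remains to bound encoding lengths. Every function in a pruned instance is made of pieces of the original one. The factorization in Lemma 2 consists of ratios of minors of $A$. The median potential is obtained from the breakpoints by polynomially many additions and subtractions. Nothing else of numerical value is carried between iterations. Hence $p$ and $R$ have polynomial length in every iteration, and so do the numbers handled by (A) and (B). □

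### 5.4 Approximate Potentials for Integer Demands

For (QP) with small integer demands, Step 4 reduces to the fast solvers in (C). We first approximate the flow and then recover a potential from it. Put $\eta=\varepsilon/(3n)$, so that $R/\eta=n^{O(1)}$.

**Lemma 6.** *For* (QP), *a vector $\hat J$ with $\alpha\|\hat J-J^*\|_\infty\le\eta$ can be found with $O(\log n)$ calls to* (C), *each on $n$ vertices and $O(m\log n)$ arcs.*

*Proof.* We will use the following bound, valid for every potential $p'$:

$$\|J(p')-J^*\|_\infty\le\tfrac12\|D^\top J(p')-f\|_1.\tag{8}$$

To see it, take $p^*\in\mathcal P$. Wherever $J(p')-J^*$ is nonzero, it has the sign of $D(p'-p^*)$. It is thus an acyclic flow, and (8) follows by decomposing it into paths.

*Rescaling.* The potential $p$ is $nR$-accurate. For this computation only, prune using $p$ and $nR$. This changes neither $J(p)$ nor $J^*$, and it ensures that $|s_e|\le nR$ on undecided edges. Ignore dead edges. Put $\lambda=\eta/(5mn)$ and write flows as $\alpha J=\alpha J(p)+\lambda y$.

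Set $\ell_e=-(s_e)_+/\lambda$ and $k_e=(-s_e)_+/\lambda$ on undecided edges. Set $\ell_e=-\infty$ and $k_e=0$ on free edges. Then $J(p+\lambda\pi)$ corresponds to

$$y(\pi)_e=\max\{\ell_e,\ (D\pi)_e-k_e\}.$$

The flow $J^*$ corresponds to some $y^*\ge\ell$ with $D^\top y^*=\alpha g/\lambda$. The finite entries of $\ell$, $k$, $y^*$ and $\alpha g/\lambda$ are polynomially bounded.

*Rounding.* Choose an integral $\bar g$ with $\|\bar g-\alpha g/\lambda\|_1\le2n$ that sums to zero on each component of the graph of edges that are not dead. Put $\bar\ell=\lfloor\ell\rfloor-n$ and $\bar k=\lfloor k\rfloor$, and consider

$$\min\Big\{\Phi(y):=\bar k^\top y+\tfrac12\|y\|_2^2\ :\ y\ge\bar\ell,\ D^\top y=\bar g\Big\}.\tag{9}$$

This problem is feasible: correct $y^*$ along a spanning forest, changing each entry by at most $n$.

Its minimizer has the form $\bar y_e=\max\{\bar\ell_e,(D\pi)_e-\bar k_e\}$ for some $\pi$. Hence $\|\bar y-y(\pi)\|_\infty\le n+1$, and so

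$$\|D^\top y(\pi)-\alpha g/\lambda\|_1\le2m(n+1)+2n.$$

Applying (8) to $p+\lambda\pi$ gives

$$\|\bar y-y^*\|_\infty\le m(n+1)+2n+1.\tag{10}$$

*Solving (9).* One call to (C) finds a feasible integral $y$ with polynomially bounded entries. We only decrease $\Phi$ from there. By strong convexity, $\|y-\bar y\|_\infty$ stays below a polynomially bounded power of two, $B$.

Let $\phi$ be the piecewise linear interpolant of $z^2/2$ at $0,\pm1,\pm2,\pm4,\dots,\pm B$. Then

$$z^2/2\le\phi(z)\le z^2+1/8\qquad(|z|\le B).$$

Find an integral circulation $z$ minimizing $\nabla\Phi(y)^\top z+\sum_e\phi(z_e)$, subject to $y+z\ge\bar\ell$ and $\|z\|_\infty\le B$. With one arc for each linear piece and all costs doubled, this is a call to (C). Comparing with $0$ shows that $\Phi(y+z)\le\Phi(y)$. Comparing with $(\bar y-y)/2$ gives

$$\Phi(y+z)-\Phi(y)\le\tfrac12\nabla\Phi(y)^\top(\bar y-y)+\tfrac14\|\bar y-y\|_2^2+\tfrac m8=\tfrac12\big(\Phi(\bar y)-\Phi(y)\big)+\tfrac m8.$$

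After $O(\log n)$ updates $y\leftarrow y+z$, we have $\Phi(y)-\Phi(\bar y)\le m/2$, and hence $\|y-\bar y\|_2\le\sqrt m$. Together with (10), this gives $\|y-y^*\|_\infty\le5mn$. Take $\hat J=J(p)+\lambda y/\alpha$. □

**Lemma 7.** *Under the hypothesis of Theorem 3, one further call to* (C) *gives an $\varepsilon$-accurate potential.*

*Proof.* Return to the instance before the temporary pruning. Form an uncapacitated network with demands $f$. Each undecided or free edge gives an arc of cost $\kappa_e=\alpha J^*_e-s_e$. Each free edge also gives a reverse arc of cost $-\kappa_e$.

We have $p+x\in\mathcal P$ exactly when $J(p+x)=J^*$. This says that $Dx\le\kappa$ on all arcs, with equality wherever $J^*$ is positive. These are the complementary slackness conditions for $J^*$ and $x$ in the linear problem on this network.

By Proposition 1(b), one such $x$ has $\operatorname{osc}x\le nR$. Replace each arc cost by its minimum with $nR$. This $x$ stays feasible, and the arcs used by $J^*$ keep their costs. So $J^*$ stays optimal, and every optimal potential $x'$ for the truncated costs satisfies $p+x'\in\mathcal P$. From now on, $\kappa$ denotes the truncated costs. They lie in $[-nR,nR]$.

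Using $\hat J$, we know $\kappa$ to within $\eta$. We can therefore compute multiples $\hat\kappa$ of $\eta$ with $\kappa\le\hat\kappa\le\kappa+3\eta$. These costs have no negative cycle. The problem with costs $\hat\kappa/\eta$ and demands $f$ has polynomially bounded integer data. Imposing the capacity $\|f\|_1+1$ does not change its optimal potentials, because some optimal flow saturates no arc. So (C) gives an optimal potential $\hat x$ for the costs $\hat\kappa$, together with a flow.

Consider the instance on this network with functions $u\,(t-\kappa_e)_+$, where $u$ exceeds every entry of that flow and of $J^*$. Its minimizers are the optimal potentials for the costs $\kappa$. The computed flow is a witness that $\hat x$ has defect at most $3\eta$ in this instance. Proposition 1(b), whose proof applies to any multigraph, gives an optimal $x'$ with $\operatorname{osc}(x'-\hat x)\le3n\eta=\varepsilon$. Hence $p+\hat x$ is $\varepsilon$-accurate. □

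*Proof of the first bound in Theorem 3.* Use the forest fit. By Lemmas 3, 6 and 7, Steps 3 and 4 take $O(\log n)$ calls to (C) and $\tilde O(m)$ further operations. An iteration thus costs $\tilde O(m+n^{1.5})$ in expectation, apart from its Newton step. Theorem 1 and Lemma 2 give $\tilde O(n^3)$ in total. Encoding lengths are bounded as in §5.3. □

### 5.5 Sparse Graphs

On sparse graphs the Newton steps dominate the cost. It is then better to keep the forest from one iteration to the next and use low-rank updates.

*Proof of the second bound in Theorem 3.* Fit $q$ to an arbitrary spanning forest $T$ of $H$. Inequalities (4) and (5) hold for any $T$. They show that each iteration other than the last discards an edge of $T$. So there are at most $m+1$ iterations, and Steps 3 and 4 cost $m^{2+o(1)}$ in total.

Let $D_T$ and $D_{\rm fr}$ be the rows of $D$ for forest edges and for free edges. Choose a root in each component of the graph of edges that are not dead, and let $\Gamma$ be the diagonal indicator matrix of the roots. A Newton step is given by

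$$
\begin{pmatrix}D_{\rm fr}^\top D_{\rm fr}+\Gamma&D_T^\top\\ D_T&0\end{pmatrix}\begin{pmatrix}p\\ y\end{pmatrix}=\begin{pmatrix}\alpha f+D_{\rm fr}^\top c_{\rm fr}\\ c_T\end{pmatrix}.\tag{11}
$$

Indeed, $f$ sums to zero on each component, so summing the first block over a component gives $\Gamma p=0$. What remains are the optimality conditions for $F$ on $\{p:D_Tp=c_T\}$, where the terms of undecided edges are constant. The matrix is nonsingular, because $D_T$ has independent rows and the upper left block is positive definite on $\ker D_T$.

Pad (11) with an identity block to a system $Az=b$ of size $2n$. Apply (E) to the transpose of $\left(\begin{smallmatrix}A&b\\0&1\end{smallmatrix}\right)$, so that one row query gives the solution.

Process discarded breakpoints one at a time. Each requires at most one replacement edge in $T$ or one new root, which can be found in $O(m)$ time. It changes $O(1)$ entries of the matrix and leads to another nonsingular matrix.

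To keep the intermediate matrices nonsingular, first overwrite the affected entries one by one with independent random integers from a sufficiently large polynomial range. Then overwrite them one by one with their final values. Every intermediate determinant is a polynomial of bounded degree in the random integers. It is not identically zero, because it specializes to the old or the new determinant. By the Schwartz–Zippel lemma, all $O(m)$ updates succeed with probability at least $1/2$. One entry of the inverse tells us whether an update would be singular, and in that case we restart.

The Newton steps therefore cost $O(mn^{1.529})$ in total. The numbers stored by (E) come from these matrices and their inverses, so they have polynomial length. □

## 6 Discussion and Conclusion

The number of Newton steps needed for exact quadratically-regularized transport is governed by the number of vertices, even when the optimal flow uses order $n^2$ edges. For uniform marginals, exact regularized transport can be computed within logarithmic factors of the classical cubic bound for assignment. For general quadratic flows on dense graphs, the exponent in the proved bound falls from $8$ to $4$.

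These results concern a new method, and they do not bound the line-search iteration of [16]. They also count arithmetic operations on exact numbers. When modest accuracy is enough, approximate solvers remain the natural choice, and we have not tested Algorithm 1 in floating point.

Several questions remain open. We have not obtained $\tilde O(n^3)$ for arbitrary real demands. The only obstacle is the cost of Steps 3 and 4, which then involve flow problems with real capacities. Lemma 4 is the only use of randomness in Theorem 2, and a deterministic replacement would make the general algorithm deterministic. Finally, an exact solution is at least as hard to compute as that of one Laplacian system, and it would be interesting to know whether regularized transport can be solved exactly in matrix multiplication time.

## References

[1] D. Adil, R. Kyng, R. Peng, S. Sachdeva. Iterative refinement for $\ell_p$-norm regression. SODA, 2019.

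[2] R. K. Ahuja, D. S. Hochbaum, J. B. Orlin. Solving the convex cost integer dual network flow problem. *Management Science* 49 (2003), 950–964.

[3] R. K. Ahuja, T. L. Magnanti, J. B. Orlin. *Network Flows*. Prentice Hall, 1993.

[4] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, T.-D. Vuong. Log-concave polynomials IV: approximate exchange, tight mixing times, and near-optimal sampling of forests. STOC, 2021.

[5] A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS, 2022.

[6] D. P. Bertsekas, L. C. Polymenakos, P. Tseng. An $\varepsilon$-relaxation method for separable convex cost network flow problems. *SIAM J. Optim.* 7 (1997).

[7] J. van den Brand, Y. T. Lee, Y. P. Liu, T. Saranurak, A. Sidford, Z. Song, D. Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. STOC, 2021.

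[8] J. van den Brand, D. Nanongkai, T. Saranurak. Dynamic matrix inverse: improved algorithms and matching conditional lower bounds. FOCS, 2019.

[9] P. Brucker. An $O(n)$ algorithm for quadratic knapsack problems. *Oper. Res. Lett.* 3 (1984).

[10] T. M. Chan. Geometric applications of a randomized optimization technique. *Discrete Comput. Geom.* 22 (1999).

[11] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS, 2022.

[12] K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM* 42 (1995).

[13] C. W. Combettes, S. Pokutta. Complexity of linear minimization and projection on some sets. arXiv:2101.10040.

[14] S. Cosares, D. S. Hochbaum. Strongly polynomial algorithms for the quadratic transportation problem with a fixed number of sources. *Math. Oper. Res.* 19 (1994).

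[15] B. Cui, H. Li, X. Miao. Extending Tardos's theorem to separable convex quadratic programming. arXiv:2610.07465.

[16] M. Essid, J. Solomon. Quadratically-regularized optimal transport on graphs. arXiv:1704.08200.

[17] Z. Galil, É. Tardos. An $O(n^2(m+n\log n)\log n)$ min-cost flow algorithm. *J. ACM* 35 (1988).

[18] A. González-Sanz, M. Nutz, A. Riveros Valdevenito. Monotonicity in quadratically regularized linear programs. arXiv:2408.07871.

[19] F. Granot, J. Skorin-Kapov. Towards a strongly polynomial algorithm for strictly convex quadratic programs: an extension of Tardos' algorithm. *Math. Program.* 46 (1990).

[20] A. Graur, A. Sidford, T.-W. Tu. Randomization for faster exact optimization of discounted Markov decision processes. arXiv:2606.05110.

[21] D. S. Hochbaum, J. G. Shanthikumar. Convex separable optimization is not much harder than linear optimization. *J. ACM* 37 (1990).

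[22] X. Li, D. Sun, K.-C. Toh. On the efficient computation of a generalized Jacobian of the projector over the Birkhoff polytope. arXiv:1702.05934.

[23] D. A. Lorenz, P. Manns, C. Meyer. Quadratically regularized optimal transport. arXiv:1903.01112.

[24] J. B. Orlin. A faster strongly polynomial minimum cost flow algorithm. *Oper. Res.* 41 (1993).

[25] J. B. Orlin. Max flows in $O(nm)$ time, or better. STOC, 2013.

[26] A. Tamir. A strongly polynomial algorithm for minimum convex separable quadratic cost flow problems on two-terminal series-parallel networks. *Math. Program.* 59 (1993).

[27] É. Tardos. A strongly polynomial minimum cost circulation algorithm. *Combinatorica* 5 (1985).

[28] L. A. Végh. A strongly polynomial algorithm for a class of minimum-cost flow problems with separable convex objectives. *SIAM J. Comput.* 45 (2016), 1729–1761.
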